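\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathscr A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\lam}{\lambda}
\newcommand{\ulam}{{\underline\lambda}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Fund}{Fund}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}

\begin{document}
\title[Spiders of arbitrary type]{Canonical bases, tilting modules and spiders of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}

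\begin{abstract}
We give a finite presentation of the monoidal category of tensor products of fundamental representations of a quantum group of any finite type. This solves, uniformly in the type, Kuperberg's problem of finding complete generators and relations for spiders of higher rank. The generators are attached to at most two strands and the relations to at most three. The coefficients of the relations are specified by finite linear algebra rather than by closed formulae. With tilting modules in place of simple modules, the presentation holds over every commutative ground ring, hence at all roots of unity and in all characteristics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\fg$ be a complex simple Lie algebra with fundamental weights $\varpi_i$, $i\in I$. Let $V_i$ be the simple module of highest weight $\varpi_i$ for the quantized enveloping algebra of $\fg$ over $\Q(q)$. The tensor products of the $V_i$ form a monoidal category, called the \emph{spider} of $\fg$ in \cite{Ku}. Taking sums and summands, one recovers from it all finite dimensional modules of type $1$. For $\mathfrak{sl}_2$ it is the Temperley--Lieb category. For $\mathfrak{sl}_m$ the following is known (\cite{CKM}, \cite{El}):
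\begin{enumerate}
\item[(a)] the spider is generated by the products and coproducts of quantum exterior powers;
\item[(b)] all relations follow from a finite list of relations on two or three strands;
\item[(c)] both statements hold over $\Z[q,q^{-1}]$, so that after any specialization they describe the category of tilting modules.
\end{enumerate}

What happens outside type $A$? Kuperberg \cite{Ku} found presentations in rank two. The main problem he left open was to find a complete set of generators and relations in higher rank. It has since been studied one family at a time. Type $C$ was solved for generic $q$ in \cite{BERT}. For type $B$ see \cite{We} and the work of Bodish, Elias and Rose beginning with \cite{BER}; the exterior powers for the quantum orthogonal group are treated in \cite{BW}. In type $F_4$ a full functor from a diagram category is constructed in \cite{SW}. Tilting modules of type $C_2$ are described in \cite{Bo}. We know of no complete presentation in types $F_4$, $E_6$, $E_7$, $E_8$, and of no analogue of (c) for any of the families $B$, $C$, $D$.

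Here we prove analogues of (a), (b) and (c) for every $\fg$ by one argument. Let $\A=\Z[q^{\pm1/N}]$, with $N$ chosen so that the braiding is defined, and let $K$ be a commutative $\A$-algebra. Fix tilting modules $T_i$ over $K$ of highest weight $\varpi_i$ (see Section 2). If $K$ is a field in which $q$ is not a root of unity, we call $q$ \emph{generic} and take $T_i$ simple. For a word $y=i_1\cdots i_n$ in $I$ put
$$T_y:=T_{i_1}\otimes\cdots\otimes T_{i_n},\qquad |y|:=\varpi_{i_1}+\cdots+\varpi_{i_n}.$$
Let $\Fund_K$ be the braided monoidal category whose objects are the words and whose morphisms $w\to y$ are the module homomorphisms $T_w\to T_y$.

Let $x$ be a word with one or two letters. For each factor $\nabla(\nu)$, $\nu<|x|$, of a good filtration of $T_x$ we introduce two \emph{vertices}
$$u:z\to x,\qquad d:x\to z,$$
where $z$ is a word of weight $\nu$. For generic $q$ these are Clebsch--Gordan maps for $V_i\otimes V_j$. Let $\cD$ be the free $K$-linear strict braided monoidal category on the objects $i\in I$ and these finitely many vertices. Let $F:\cD\to\Fund_K$ be the evaluation functor. Definitions \ref{rel1} and \ref{rel2} give five finite families of relations:
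\begin{enumerate}
\item[(R1)] skein relations, which remove a double crossing or a crossing of two equal letters;
\item[(R2)] relations by which a vertex absorbs a crossing or a neighbouring strand;
\item[(R3)] exchange relations, which rewrite $du$, $(1\otimes d)(u\otimes1)$ and $(d\otimes1)(1\otimes u)$;
\item[(R4)] linear dependences between the vertices attached to a word with at most three letters;
\item[(R5)] the commutation of each vertex with the ribbon twist.
\end{enumerate}
We prove two theorems.

\begin{thm}\label{main1}
For every $\fg$ and every commutative $\A$-algebra $K$, the functor $F$ is full.
\end{thm}

\begin{thm}\label{main2}
The kernel of $F$ is generated as a monoidal ideal
\begin{enumerate}
\item by {\rm(R1), (R2), (R3), (R5)}, if $q$ is generic;
\item by {\rm(R1), (R2), (R3), (R4)}, for every commutative $\A$-algebra $K$.
\end{enumerate}
\end{thm}

So in Kuperberg's setting the only relations on three strands, apart from the axioms of a braiding, are the exchange relations.

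The presentation is less explicit than those of \cite{Ku}, \cite{CKM} and \cite{BERT} in two respects. The word $z$ may have several letters, so a vertex need not be trivalent. Also, the coefficients of a relation are found by solving a finite linear system involving only modules of highest weight at most $\varpi_i+\varpi_j+\varpi_k$; we do not give product formulae for them.

\begin{cor}\label{cor1}
Over any field and for any invertible $q^{1/N}$, the category of tilting modules is the additive idempotent completion of the finitely presented category $\cD/\langle\text{\rm(R1)--(R4)}\rangle$. This applies in particular to the tilting modules of a split simply connected simple algebraic group in any characteristic.
\end{cor}

The theorems also reduce the completeness of other presentations to finitely many morphism spaces. Call a word $w$ \emph{small} if $|w|\le|x|$ for some word $x$ with at most three letters. There are finitely many small words.

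\begin{cor}\label{cor2}
Let $\Phi:\cV\to\Fund_K$ be a strict braided monoidal $K$-linear functor which is bijective on objects. Suppose that $\cV$ is generated by morphisms between small words, and that $\Phi$ is bijective on morphisms between small words. Then $\Phi$ is an isomorphism.
\end{cor}

Our method comes from Hu's proof of integral Schur--Weyl duality in type $C$ \cite{Hu}. There, maps are studied one Weyl layer at a time, and compatibility with the canonical bases of Lusztig's based modules shows that they split over $\Z[q,q^{-1}]$. We apply this idea to a whole complex, the bar complex of the quantum flag algebra $\bigoplus_\lam\nabla(\lam)$. In canonical bases its differential does not involve $q$, and the multiplicity complex of each layer is a direct summand. Exactness can therefore be tested at $q=1$, where it is the Koszul theorem of Inamdar--Mehta \cite{IM} and Bezrukavnikov \cite{Be}. Exactness in degree $2$ gives the generators, and exactness in degree $3$ gives the relations.

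Some other ideas are borrowed. Filtering morphisms by the weights through which they factor is the principle behind the cellular bases of \cite{AST} and the light ladders of \cite{El}. The rewriting in Section 5 is in the spirit of the diamond lemma \cite{Bg}. The use of the twist in Section 6 imitates Kostant's Casimir argument for the quadratic equations of flag varieties. The flag algebra was used to reconstruct quantum groups of type $A_2$ by Ohn \cite{Oh}.

Section 2 sets up modules and diagrams. Section 3 treats the bar complex, and Section 4 deduces Theorem \ref{main1}. Section 5 states the relations and uses them to straighten diagrams. Theorem \ref{main2} is proved in Section 6 for generic $q$ and in Section 7 in general.

\section{Tilting modules and diagrams}

This section fixes the notation and proves two elementary lemmas.

Let $X$ be the weight lattice, $X^+$ the set of dominant weights and $\le$ the dominance order. Normalize the form $(\,,)$ so that short roots have square length $2$, and choose $N\geq1$ with $N(X,X)\subseteq\Z$. For $\lam=\sum a_i\varpi_i\in X^+$ put
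$$\ell(\lam):=\sum a_i,\qquad h(\lam):=\langle\lam,2\rho^\vee\rangle .$$
The \emph{height} $h$ is additive, takes positive integer values on $X^+\setminus\{0\}$, and is strictly increasing for $<$. For a word $y$ we write $\ell(y)=\ell(|y|)$ and $h(y)=h(|y|)$. Thus $\ell(y)$ is the number of letters.

A \emph{module} is a unital module, finitely generated over $K$, for Lusztig's modified algebra $\dot U_K$ \cite[Chapters 23, 31]{Lu}. Let $\Delta(\lam)$ be the Weyl module, with highest weight vector $v_\lam$. Let $\nabla(\lam):=\Delta(-w_0\lam)^*$, and let $v^\lam\in\nabla(\lam)$ be dual to the canonical basis vector of lowest weight. We use the following standard facts (see \cite[Chapter 27]{Lu}, \cite{APW}, \cite{Ka}).
\begin{enumerate}
\item[(F1)] $\Hom(\Delta(\lam),\nabla(\mu))$ is $K$ if $\lam=\mu$ and $0$ otherwise, and $\Ext^1(\Delta(\lam),\nabla(\mu))=0$. Hence, for $\Delta$-filtered $M$, the functor $\Hom(M,-)$ is exact on $\nabla$-filtered modules and takes them to free $K$-modules of finite rank. The dual statement also holds.
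\item[(F2)] The $\Delta$-filtered modules are closed under tensor products, and so are the $\nabla$-filtered modules.
\item[(F3)] Let $M$ be $\Delta$-filtered or $\nabla$-filtered, with all weights $\le\lam$ and with $M_\lam$ of rank one. Restriction to the weight $\lam$ gives $\Hom(\Delta(\lam),M)\cong M_\lam$ and $\Hom(M,\nabla(\lam))\cong M_\lam^*$. If $M$ is $\nabla$-filtered, a generator of $\Hom(M,\nabla(\lam))$ is surjective with $\nabla$-filtered kernel. The dual statement also holds.
\end{enumerate}

For each $i$ we fix a module $T_i$ having both a $\Delta$-filtration and a $\nabla$-filtration, in which the label $\varpi_i$ occurs once and all other labels are smaller. Any such choice will do. Over a field one can take the indecomposable tilting module. Over $\Z[q,q^{-1}]$ such modules exist by Ringel's construction in the form \cite[Proposition 4.26]{Ro}, applied to the generalized $q$-Schur algebras of \cite{Do}; finitely generated projective modules over this ring are free \cite{Sw}. By base change they exist over every $K$.

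Choose a generator of the highest weight space of each $T_i$, and let $v_y\in T_y$ be the tensor product of these generators. For $\lam=|y|$, (F3) gives maps
$$p_y:T_y\to\nabla(\lam),\quad v_y\mapsto v^\lam,\qquad\qquad \iota_y:\Delta(\lam)\to T_y,\quad v_\lam\mapsto v_y .$$
By (F1),
\begin{equation}\label{vanish}
\Hom(T_w,\nabla(\lam))=0\quad\text{unless }\lam\le|w| .
\end{equation}

Each statement below has a \emph{mirror image}, obtained by reversing all arrows and exchanging $\nabla,p,u$ with $\Delta,\iota,d$. The mirror image of its proof proves it, and we shall use this freely.

\begin{lem}\label{res}
\begin{enumerate}
\item For each word $y$ there is a finite exact sequence
$$\cdots\to P_2\xrightarrow{\partial_2}P_1\xrightarrow{\partial_1}P_0=T_y\xrightarrow{p_y}\nabla(|y|)\to0$$
with $\nabla$-filtered kernels, in which each $P_j$, $j\ge1$, is a finite direct sum of modules $T_z$ with $|z|<|y|$.
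\item Let $P^1,\dots,P^k$ be such resolutions for words $y_1,\dots,y_k$. For every word $w$, the complex $\Hom(T_w,P^1\otimes\cdots\otimes P^k)$ is a resolution of
$$\Hom\bigl(T_w,\nabla(|y_1|)\otimes\cdots\otimes\nabla(|y_k|)\bigr).$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $0=M_0\subset\cdots\subset M_r=M$ be a filtration with $M_j/M_{j-1}\cong\nabla(\nu_j)$. Choose words $z_j$ of weight $\nu_j$. By (F1), $p_{z_j}$ lifts to a map $T_{z_j}\to M_j$. The sum $\bigoplus_jT_{z_j}\to M$ is surjective. Its kernel is filtered by the modules $\Ker p_{z_j}$, so it is $\nabla$-filtered, and each of its labels is smaller than some $\nu_j$. Starting from $M=\Ker p_y$ and repeating, we get (1).

By (F1) and (F2), the sequence in (1) stays exact if we tensor it on either side with $\nabla$-filtered modules and then apply $\Hom(T_w,-)$. Replacing the $P^a$ by $\nabla(|y_a|)$ one at a time gives (2).
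\end{proof}

\begin{dfn}
For each word $x$ with one or two letters, fix a resolution as constructed above. The \emph{$u$-vertices} with target $x$ are the components $T_z\to T_x$ of $\partial_1$. The \emph{$d$-vertices} with source $x$ are given by the mirror construction.
\end{dfn}

By Lemma \ref{res}, for such $x$,
\begin{equation}\label{cover}
\text{every $f:T_w\to T_x$ with $p_xf=0$ has the form $\textstyle\sum_u u\,t_u$,}
\end{equation}
where the $t_u$ are module homomorphisms.

Let $\sigma$ be the braiding \cite[Chapter 32]{Lu}, in the convention for which $\sigma_{x,y}(v_x\otimes v_y)=q^{(|x|,|y|)}v_y\otimes v_x$. Put $s_{ij}:=q^{-(\varpi_i,\varpi_j)}\sigma_{i,j}$. A \emph{layer} is a morphism $1\otimes g\otimes1$ of $\cD$, where $g$ is a $u$-vertex, a $d$-vertex or a \emph{crossing} $s_{ij}^{\pm1}$. These respectively raise, lower and preserve the weight of a word.

A \emph{diagram} is a composite of layers. Its \emph{levels} are the words through which it passes, including its source and target. Diagrams span the morphism spaces of $\cD$. A \emph{braid} is a diagram made of crossings. A braid $\gamma:y\to y'$ satisfies $p_{y'}F(\gamma)=p_y$.

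A diagram is \emph{reduced} if no $d$-layer is applied after a $u$-layer. Each level of a reduced diagram $w\to y$ has weight $\le|w|$ or $\le|y|$.

\begin{lem}\label{braids}
Fix $\lam$. Suppose that the braids act functorially on a family of $K$-modules $E_y$, $|y|=\lam$. If all the braids $1\otimes s_{ji}s_{ij}\otimes1$ and $1\otimes s_{ii}\otimes1$ act as the identity, then the action of a braid depends only on its source and target.
\end{lem}

\begin{proof}
By the first condition the action depends only on the source and the underlying permutation. The stabilizer of a word in the symmetric group is generated by transpositions of equal letters. Each of these is conjugate to a transposition of adjacent equal letters, which acts trivially by the second condition.
\end{proof}

\section{Canonical bases and the bar complex}

The aim of this section is an exactness theorem which holds for all $K$ and survives the functor $\Hom(T_w,-)$.

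By (F3) there are unique homomorphisms
$$\chi:\Delta(\lam+\mu)\to\Delta(\lam)\otimes\Delta(\mu),\qquad m:\nabla(\lam)\otimes\nabla(\mu)\to\nabla(\lam+\mu)$$
with $\chi(v_{\lam+\mu})=v_\lam\otimes v_\mu$ and $m(v^\lam\otimes v^\mu)=v^{\lam+\mu}$. By uniqueness $\chi$ is coassociative and $m$ is associative.

A \emph{composition} of $\lam$ is a sequence $\ulam=(\lam_1,\dots,\lam_k)$ of nonzero dominant weights with sum $\lam$. Fix $\lam\ne0$ and a word $w$, and put
$$Z_\ulam:=\Hom\bigl(T_w,\nabla(\lam_1)\otimes\cdots\otimes\nabla(\lam_k)\bigr),\qquad Z_k:=\bigoplus_{\ulam\text{ with $k$ parts}}Z_\ulam .$$
Let $m_a$ multiply the factors in positions $a$ and $a+1$. The differential $\sum_a(-1)^am_a$ makes $Z_\bullet$ a chain complex.

\begin{thm}\label{bar}
$H_k(Z_\bullet)=0$ for all $k<\ell(\lam)$. The same holds for the mirror complex, formed from the spaces $\Hom(\Delta(\lam_1)\otimes\cdots\otimes\Delta(\lam_k),T_w)$.
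\end{thm}

The proof uses two results of Lusztig on based modules, and one result from geometry.
\begin{enumerate}
\item[(L1)] \cite[27.3]{Lu}. The tensor product of based modules $(M,B)$ and $(M',B')$ is based. Its basis element $b\diamond b'$ is the unique element of
$$b\otimes b'+\sum_{b_1,b_1'} q^{-1}\Z[q^{-1}]\,b_1\otimes b_1'$$
fixed by the involution built from the quasi-$R$-matrix and the bar involutions of $M$ and $M'$. This construction is associative.
\item[(L2)] \cite[27.1.7, 27.1.8, 27.2.1]{Lu}. The basis of a based module has a partition $B=\bigsqcup_\nu B[\nu]$ such that $\bigcup_{\nu'\ge\nu}B[\nu']$ spans, over $\Q(q)$, the sum of the isotypic components of highest weight $\ge\nu$. The subquotient spanned by $B[\nu]$ is isomorphic, as a based module, to a direct sum of copies of $\Delta(\nu)$.
\item[(K)] \cite{IM}, \cite{Be}; see \cite[Theorem 3.5.3]{BK}. Let $G$ be the simply connected group of type $\fg$ over an algebraically closed field $\Bbbk$ of any characteristic, and let $\mathcal B$ be its flag variety. The algebra $R=\bigoplus_{\lam\in X^+}H^0(\mathcal B,\mathcal L_\lam)$, graded by $\ell$, is Koszul. That is, $\Tor^R_k(\Bbbk,\Bbbk)_\lam=0$ unless $k=\ell(\lam)$.
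\end{enumerate}

\begin{lem}\label{based}
Over $\Z[q,q^{-1}]$, each map $1\otimes\chi\otimes1$ between tensor products of Weyl modules sends $B[\nu]$ into $B[\nu]$, for every $\nu$.
\end{lem}

\begin{proof}
By (L2), applied to the largest weight of $\Delta(\lam)\otimes\Delta(\mu)$, the map $\chi$ is injective and sends basis elements to basis elements. In particular it commutes with the bar involutions. The characterization in (L1) now gives $(\chi\otimes1)(b\diamond b')=\chi(b)\diamond b'$, and similarly on the other side. Finally, under an injective homomorphism, a vector lies in the sum of the isotypic components of highest weight $\ge\nu$ if and only if its image does. Hence the labels $\nu$ are preserved.
\end{proof}

In particular $\chi$ sends the lowest canonical basis vector to the tensor product of the lowest ones. So the maps $m$ are the transposes of the maps $\chi$.

\begin{proof}[Proof of Theorem \ref{bar}]
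Put $n=\ell(\lam)$. For $1\le k\le n$ let
$$C^k:=\bigoplus_{\ulam\text{ with $k$ parts}}\Delta(\lam_1)\otimes\cdots\otimes\Delta(\lam_k).$$
The alternating sum of the maps $1\otimes\chi\otimes1$ makes $C^\bullet$ a cochain complex of modules. By Lemma \ref{based}, the $\Z$-span $C_\Z$ of the canonical bases is stable under the differential. Hence for every $K$ we have $C=C_\Z\otimes_\Z K$ as a complex of $K$-modules.

Take $K=\Bbbk$ and $q=1$. Then $C$ is dual to the part of degree $\lam$ of the reduced bar complex of $R$. By (K), $C_\Z\otimes\Bbbk$ is exact in degrees $<n$, in every characteristic.

Let $C[\nu]\subseteq C_\Z$ be spanned by the elements of weight $\nu$ in the sets $B[\nu]$. The differential preserves both the weight and the label of a basis element. Hence $C[\nu]$ is a direct summand of the complex $C_\Z$, and it too is exact in degrees $<n$ over every field. It is a complex of free abelian groups of finite rank in degrees $1,\dots,n$. Therefore it is the direct sum of a contractible complex and a free abelian group in degree $n$.

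Return to an arbitrary $K$. By (L2), $C$ has a finite filtration by subcomplexes of modules whose subquotients are the complexes $\Delta(\nu)\otimes_\Z C[\nu]$. Here we use that a homomorphism between sums of copies of $\Delta(\nu)$ is determined on highest weight vectors. By (F1), $\Hom(C,T_w)$ has a filtration with subquotients
$$\Hom(\Delta(\nu),T_w)\otimes_\Z C[\nu]^* .$$
These are exact in degrees $<n$, which proves the second assertion.

For the first, dualize the complex $C$ attached to $-w_0\lam$. Up to signs, this gives the complex of tensor products of the $\nabla(\lam_a)$, with a filtration whose subquotients are $\Delta(\nu)^*\otimes_\Z C[\nu]^*$. Now apply $\Hom(T_w,-)$ and use (F1) in the same way.
\end{proof}

\section{Generation by vertices}

We now deduce Theorem \ref{main1} from the vanishing of $H_2(Z_\bullet)$.

\begin{lem}\label{quad}
Every homomorphism $f:T_w\to T_y$ with $p_yf=0$ is a sum of maps $F(\gamma\upsilon)f'$, where $\gamma$ is a braid, $\upsilon$ is a $u$-layer and $f'$ is a homomorphism.
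\end{lem}

\begin{proof}
Put $\lam=|y|$ and use induction on $n=\ell(y)$. The case $n=0$ is trivial, and the cases $n=1,2$ are \eqref{cover}. Let $n\ge3$. By Lemma \ref{res} the map $f$ factors through $P_1$, so we may assume $|w|<\lam$. Then $Z_1=0$ by \eqref{vanish}.

For each word $y$ of weight $\lam$, let $Q_y$ be the quotient of $\Hom(T_w,T_y)$ by the span of the maps $F(\gamma\upsilon)f'$. We must show that $Q_y=0$. The braids act on the $Q_y$. By \eqref{cover}, applied to $s_{ji}s_{ij}-1$ and $s_{ii}-1$, the hypothesis of Lemma \ref{braids} holds. So the braids identify all the $Q_y$ with one $K$-module $Q$.

Let $\ulam$ be a composition of $\lam$ with $k\ge2$ parts. Choose words $y_a$ of weight $\lam_a$ and put $y=y_1\cdots y_k$. By Lemma \ref{res}(2), composition with $p_{y_1}\otimes\cdots\otimes p_{y_k}$ maps $\Hom(T_w,T_y)$ onto $Z_\ulam$. Its kernel is spanned by maps $(1\otimes g\otimes1)f'$, where $g$ has target $T_{y_a}$ and $p_{y_a}g=0$. These vanish in $Q_y$ by induction. We obtain a surjection
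$$\phi_\ulam:Z_\ulam\to Q .$$
It does not depend on the words $y_a$, since different choices are related by braids on the separate blocks. Consequently
$$\phi_{(\lam_1+\lam_2,\lam_3)}\,m_1=\phi_{(\lam_1,\lam_2,\lam_3)}=\phi_{(\lam_1,\lam_2+\lam_3)}\,m_2 .$$
Thus the surjection $Z_2\to Q$ given by the sum of the $\phi_{(\lam_1,\lam_2)}$ kills the image of $Z_3$. By Theorem \ref{bar} this image is all of $Z_2$. Hence $Q=0$.
\end{proof}

Theorem \ref{main1} is contained in the following sharper statement.

\begin{cor}\label{full}
Every homomorphism $f:T_w\to T_y$ is the image under $F$ of a linear combination of reduced diagrams.
\end{cor}

\begin{proof}
Use induction on $h(w)+h(y)$. By mirror symmetry we may assume $|y|\not<|w|$. If $|y|\ne|w|$, then $p_yf=0$ by \eqref{vanish}. If $|y|=|w|$, then $p_yf$ is a multiple of $p_w$, and after subtracting a multiple of a braid we again have $p_yf=0$. Apply Lemma \ref{quad}, and then the induction hypothesis to each $f'$. A reduced diagram followed by a $u$-layer and a braid is reduced.
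\end{proof}

\section{The relations and a straightening law}

In this section we define the relations and show that the first three families turn every diagram into a combination of reduced ones.

For a morphism $t$ of $\Fund_K$, let $[t]$ denote a linear combination of reduced diagrams with $F[t]=t$. It exists by Corollary \ref{full}, and any choice is allowed.

\begin{dfn}\label{rel1}
In each relation below, the homomorphisms $t$ are chosen once, so that the relation becomes true after applying $F$.
\begin{enumerate}
\item[(R1)] For $g=s_{ji}s_{ij}$ and for $g=s_{ii}$, acting on a two-letter word $x$,
$$g=1+\sum_{u,d}u\,[t_{u,d}]\,d ,$$
where $u$ has target $x$ and $d$ has source $x$.
\item[(R2)] Let $g=s_{ij}^{\pm1}u$, where the target of $u$ has two letters, or let $g=u\otimes1_j$ or $1_j\otimes u$, where the target of $u$ has one letter. Then
$$g=\sum_{u'}u'\,[t_{u'}],$$
where $u'$ has the same target as $g$. We also impose the mirror images.
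\item[(R3)] If the target of $u$ is the source of $d$, then $du=[t]$. If $u$ has target $ij$ and $d$ has source $jk$, then
$$(1_i\otimes d)(u\otimes1_k)=[t].$$
If $u$ has target $jk$ and $d$ has source $ij$, then
$$(d\otimes1_k)(1_i\otimes u)=[t].$$
\end{enumerate}
\end{dfn}

The homomorphisms needed in (R1) and (R2) exist by \eqref{vanish}, \eqref{cover} and their mirror images. Each relation is attached to a word $x$ with at most three letters, and all levels of its terms $[t]$ have weight $<|x|$.

For $\mathfrak{sl}_2$ the vertices are the cup and the cap. Then (R1) is the Kauffman bracket relation and its square, (R2) removes a curl, and (R3) evaluates the circle and the two zigzags.

Let $y$ be a word with $n$ letters. For $S\subseteq\{1,\dots,n\}$ let $y_S$ be the corresponding subword. Let
$$b_S:y_S\,y_{S^c}\to y$$
be the positive permutation braid, written with $\sigma$, which shuffles the two subwords into their places. It is a unit multiple of a braid in our sense. Two identities hold in any braided category.
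\begin{enumerate}
\item[(B1)] Let $J$ be an interval of $\{1,\dots,n\}$ contained in $S$ or in $S^c$, and let $g$ be a morphism with source $y_J$. Then $(1\otimes g\otimes1)b_S=b'(1\otimes g\otimes1)$, where $b'$ is the corresponding shuffle for the new word.
\item[(B2)] If $S\subseteq S'$, then $b_S=b_{S'}(b_S^{S'}\otimes1)(1_{y_S}\otimes\gamma)$. Here $b_S^{S'}$ is the shuffle for $S$ inside $y_{S'}$, and $\gamma$ is the inverse of a shuffle.
\end{enumerate}
The first is naturality. The second compares the two ways of shuffling the three subwords indexed by $S$, $S'\setminus S$ and $(S')^c$.

We define the \emph{standard maps} into $y$. If $n=1$, they are the $u$-vertices with target $y$. If $n\ge2$, they are the morphisms $b_S(u\otimes1)$, where $S$ has two elements and $u$ is a vertex with target $y_S$.

\begin{lem}\label{peak}
Work modulo {\rm(R1)--(R3)}. Fix $\lam\neq0$, and call a diagram \emph{low} if all its levels have weight $<\lam$. For $|y|=\lam$ let $M_y$ be the span of the morphisms $\upsilon t$, with $\upsilon$ a standard map into $y$ and $t$ low. Then:
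\begin{enumerate}
\item[(a)] $M_y$ contains every $u$-layer with target $y$;
\item[(b)] every $d$-layer with source $y$ maps $M_y$ into the span of the low diagrams;
\item[(c)] every crossing layer $y\to y'$ maps $M_y$ into $M_{y'}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $n=\ell(\lam)$. For $n=1$ only (b) needs proof, and it follows from (R3). Let $n\ge2$. By (R2) we need only consider vertices attached to two letters. Then (a) follows from (B1) with $J=S$. We prove (b) and (c) in three cases.
\smallskip

\noindent\emph{Case 1: $n=2$.} Here (b) follows from (R3), and (c) from (R2).
\smallskip

\noindent\emph{Case 2: $n=3$.} Write $s_1,s_2$ for the positive crossing layers in the two positions, and omit the words from the notation. Let $A$ be the span of the morphisms $(u\otimes1)t$, and $C$ the span of the morphisms $(1\otimes u)t$, with $t$ low. Naturality gives $C=s_1s_2A$. Hence
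$$M=A+s_2A+C,\qquad s_2A=s_1^{-1}C .$$
Assertion (b) holds on $A$ and on $C$ by (R3). By the mirror image of (R2), $d\otimes1$ absorbs $s_1^{-1}$ and $1\otimes d$ absorbs $s_2$. So (b) holds on $s_2A$ as well.

By (R2), $s_1^{\pm1}A\subseteq A$ and $s_2^{\pm1}C\subseteq C$. By (R1) and (b), $(s_1^2-1)M\subseteq A$ and $(s_2^2-1)M\subseteq C$. Therefore $(s_a-s_a^{-1})M\subseteq M$ for $a=1,2$. So it is enough that each of the three summands of $M$ be mapped into $M$ by one of $s_a$, $s_a^{-1}$. This holds because
\begin{align*}
s_1A&\subseteq A,& s_1(s_2A)&=C,& s_1^{-1}C&=s_2A,\\
s_2A&\subseteq M,& s_2^{-1}(s_2A)&=A,& s_2C&\subseteq C .
\end{align*}

\noindent\emph{Case 3: $n\ge4$.} Let $g$ be a $d$-vertex or a crossing acting on an interval $J$ of two letters, and consider
$$e=(1\otimes g\otimes1)\,b_S\,(u\otimes1).$$
Suppose first that $J\cap S=\emptyset$. By (B1) and the interchange law,
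$$e=b'(u\otimes1)(1\otimes g\otimes1).$$
If $g$ is a $d$-vertex, this is a unit multiple of a low diagram. If $g$ is a crossing, it lies in $M_{y'}$.

Otherwise $S':=S\cup J$ has at most three elements. By (B1) and (B2),
$$e=b'\,(e'\otimes1)(1\otimes\gamma),\qquad e':=(1\otimes g\otimes1)\,b_S^{S'}(u\otimes1).$$
Case 1 or Case 2 applies to $e'$, with the weight $|y_{S'}|$ in place of $\lam$. A diagram which is low for that weight becomes low for $\lam$ when the remaining strands are added. This proves (b). For (c) we have $b'=b_{S'}$, and (B2) shows that $b_{S'}(\upsilon'\otimes1)\in M_{y'}$ for each standard map $\upsilon'$ into $y'_{S'}$.
\end{proof}

\begin{thm}\label{straight}
Modulo {\rm(R1)--(R3)}, every diagram is a linear combination of reduced diagrams.
\end{thm}

\begin{proof}
A diagram which is not reduced contains a $u$-layer followed by a braid and then by a $d$-layer. Let $\lam$ be the weight of the levels of this braid. By Lemma \ref{peak}, this part of the diagram equals a combination of diagrams whose levels all have weight $<\lam$. In each resulting term, at least one level of height $h(\lam)$ has been removed, and only levels of smaller height have been inserted. The multiset order on finite multisets of natural numbers is well founded, so the theorem follows by induction on the multiset of heights of the levels.
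\end{proof}

It remains to define the last two families. Let $x$ have one, two or three letters, and let $|w|<|x|$. Write $z(\upsilon)$ for the source of a standard map $\upsilon$ into $x$, and consider
\begin{equation}\label{syz}
\bigoplus_\upsilon\Hom(T_w,T_{z(\upsilon)})\to\Hom(T_w,T_x),\qquad (t_\upsilon)\mapsto\sum_\upsilon F(\upsilon)t_\upsilon .
\end{equation}
This map is surjective by Lemmas \ref{quad} and \ref{peak}. Both sides are free of finite rank, so its kernel is finitely generated.

For generic $q$, put $c(\nu):=(\nu,\nu+2\rho)$. Define $\theta_y:y\to y$ in $\cD$ by
\begin{equation}\label{twist}
\theta_\emptyset=1,\qquad\theta_i=q^{c(\varpi_i)},\qquad \theta_{xy}=\sigma_{y,x}\sigma_{x,y}(\theta_x\otimes\theta_y).
\end{equation}
Thus $\theta_y$ is $q^{c(|y|)}$ times the full twist written in the crossings $s_{ij}$. Its image $F(\theta_y)$ is the ribbon twist, which acts as $q^{c(\nu)}$ on the isotypic component of highest weight $\nu$ (see \cite{CP}).

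\begin{dfn}\label{rel2}
The remaining relations are the following.
\begin{enumerate}
\item[(R4)] For each of the finitely many pairs $(w,x)$ above, and each $(t_\upsilon)$ in a finite generating set of the kernel of \eqref{syz},
$$\sum_\upsilon\upsilon\,[t_\upsilon]=0 .$$
We also impose the mirror images.
\item[(R5)] For generic $q$ and all vertices $u:z\to x$ and $d:x\to z$,
$$\theta_xu=u\theta_z,\qquad d\theta_x=\theta_zd .$$
\end{enumerate}
\end{dfn}

All five families are killed by $F$.

\section{Proof of Theorem \ref{main2} in the case where $q$ is generic}

We begin with a reduction which is valid for every $K$ and will be used again in Section 7. Let $\cW$ be the quotient of $\cD$ by the relations listed in either part of Theorem \ref{main2}. We keep the name $F$ for the full functor $\cW\to\Fund_K$, and we allow formal direct sums of words. For $\lam\in X^+$ consider the statement
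\begin{enumerate}
\item[$(A_\lam)$] $F$ is injective on $\cW(w,y)$ and on $\cW(y,w)$ whenever $|w|<|y|=\lam$.
\end{enumerate}

\begin{lem}\label{reduce}
If $(A_\mu)$ holds for all $\mu$ with $h(\mu)<r$, then $F$ is bijective on $\cW(w,y)$ for all words with $h(w),h(y)<r$.
\end{lem}

\begin{proof}
Use induction on $h(w)+h(y)$. By mirror symmetry assume $|y|\not<|w|$, and put $\lam=|y|$. Let $L\subseteq\cW(w,y)$ be spanned by the morphisms which factor through a word of weight $<\lam$.

A reduced diagram $w\to y$ containing a $u$-layer lies in $L$. A reduced diagram without $u$-layers forces $|w|=\lam$, and is then a braid. By (R1) and Lemma \ref{braids}, all braids $w\to y$ are congruent modulo $L$. Moreover $p_yF(L)=0$, whereas for a braid $\gamma$ the map $p_yF(\gamma)=p_w$ generates a free $K$-module. Theorem \ref{straight} therefore shows that every $e\in\cW(w,y)$ with $F(e)=0$ lies in $L$.

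Take a resolution for $y$ as in Lemma \ref{res}, and lift $\partial_1,\partial_2$ to $\cW$. By $(A_\lam)$ we have $\partial_1\partial_2=0$ in $\cW$. A morphism $z\to y$ with $|z|<\lam$ factors through $\partial_1$ in $\Fund_K$, and hence in $\cW$ by fullness and $(A_\lam)$. So $e=\partial_1g$ with $g\in\cW(w,P_1)$. Since $F(e)=0$, Lemma \ref{res} and fullness give $g'\in\cW(w,P_2)$ with $F(g)=F(\partial_2g')$. By induction $F$ is injective on $\cW(w,P_1)$. Thus $g=\partial_2g'$ and $e=0$.
\end{proof}

It therefore suffices to prove $(A_\lam)$ by induction on $h(\lam)$. By Lemma \ref{reduce} we may assume that
\begin{equation}\label{ind}
\text{$F$ is bijective on morphisms between words of height $<h(\lam)$.}
\end{equation}
Fix a word $w$ with $|w|<\lam$. For $|y|=\lam$ put
$$E_y:=\cW(w,y),\qquad \cN_y:=\Ker\bigl(F:E_y\to\Hom(T_w,T_y)\bigr).$$
By mirror symmetry, we only have to show that $\cN_y=0$.

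\begin{lem}\label{trivial}
The map $\cN_y\to\cN_{y'}$ induced by a braid depends only on $y$ and $y'$.
\end{lem}

\begin{proof}
By \eqref{ind}, every $d$-layer annihilates $\cN_y$. Now apply (R1) and Lemma \ref{braids}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(1)]
The family $\theta$ commutes with the crossings, and by (R5) it commutes with the vertices. By \eqref{twist} and the naturality of $\sigma$, it commutes with every layer, hence with every morphism of $\cW$.

Let $e\in\cN_y$. Lemma \ref{trivial} gives $\theta_ye=q^{c(\lam)}e$. Therefore
$$e\,\bigl(\theta_w-q^{c(\lam)}\bigr)=0 .$$
The eigenvalues of $F(\theta_w)$ are of the form $q^{c(\nu)}$ with $\nu$ dominant and $\nu<\lam$. For such $\nu$, the difference $c(\lam)-c(\nu)=(\lam-\nu,\lam+\nu+2\rho)$ is a positive integer. As $q$ is not a root of unity, $F(\theta_w)-q^{c(\lam)}$ is invertible. By \eqref{ind}, $\theta_w-q^{c(\lam)}$ is invertible in $\cW$. Hence $e=0$.
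\end{proof}

\section{Proof of Theorem \ref{main2} in the general case}

At roots of unity the twist no longer separates the weights, and we use the vanishing of $H_3(Z_\bullet)$ instead. Now $K$ is arbitrary and $\cW$ is defined by (R1)--(R4). We keep $\lam$, $w$ and the hypothesis \eqref{ind}. By Lemma \ref{trivial} we identify all the $\cN_y$ with one $K$-module $\cN$.

Since $|w|<\lam$, every reduced diagram $w\to y$ contains a $u$-layer. So Theorem \ref{straight} shows that
\begin{equation}\label{span}
\text{$E_y$ is spanned by morphisms $\gamma\upsilon g$, with $\gamma$ a braid and $\upsilon$ a $u$-layer.}
\end{equation}

\begin{lem}\label{short}
If $\ell(\lam)\le3$, then $\cN=0$.
\end{lem}

\begin{proof}
Let $e\in\cN_y$. By \eqref{span} and Lemma \ref{peak}, $e=\sum_\upsilon\upsilon g_\upsilon$, where $\upsilon$ now runs over the standard maps into $y$. The family $(F(g_\upsilon))$ lies in the kernel of \eqref{syz}. By \eqref{ind}, $(g_\upsilon)$ is then a linear combination of the families $([t_\upsilon])$ occurring in (R4). Hence $e=0$.
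\end{proof}

From now on let $\ell(\lam)\ge4$. Let $\ulam$ be a composition of $\lam$ with $k\ge2$ parts. Choose words $y_a$ of weight $\lam_a$, and put $y=y_1\cdots y_k$. Let $L(y_1,\dots,y_k)\subseteq E_y$ be spanned by the morphisms $(1\otimes f\otimes1)g$, where $f\in\cW(z,y_a)$ for some $a$ and some word $z$ with $|z|<\lam_a$. Define
$$\widetilde Z_\ulam:=E_y/L(y_1,\dots,y_k).$$

\begin{lem}\label{ses}
The map $e\mapsto(p_{y_1}\otimes\cdots\otimes p_{y_k})F(e)$ induces an exact sequence
$$0\to\cN\to\widetilde Z_\ulam\to Z_\ulam\to0 .$$
\end{lem}

\begin{proof}
Write $L=L(y_1,\dots,y_k)$. Take resolutions $P^a$ for the words $y_a$ as in Lemma \ref{res}. Since $k\ge2$, we have $h(y_a)<h(\lam)$. By \eqref{ind}, each $P^a$ lifts uniquely to a complex in $\cW$, and every $f\in\cW(z,y_a)$ with $|z|<\lam_a$ factors through $P^a_1$. Form the complex $P=P^1\otimes\cdots\otimes P^k$ in $\cW$. Then $L=\partial_1\cW(w,P_1)$.

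The objects $P_1$ and $P_2$ are sums of words of weight $<\lam$. So $F$ is bijective on $\cW(w,P_1)$ and on $\cW(w,P_2)$. By Lemma \ref{res}(2), $F(L)$ is the kernel of the surjection $\Hom(T_w,T_y)\to Z_\ulam$.

If $F(\partial_1g)=0$, the same lemma gives $g=\partial_2g'$, and so $\partial_1g=0$. Thus $L\cap\cN_y=0$. Since $F$ maps $E_y$ onto $\Hom(T_w,T_y)$, the sequence is exact.
\end{proof}

The module $\widetilde Z_\ulam$ is independent of the words $y_a$, up to a canonical isomorphism. Indeed, braids on the separate blocks preserve the submodules $L(y_1,\dots,y_k)$. By (R1) and Lemma \ref{braids}, applied to each block, the induced map depends only on the source and target.

For $k\ge3$, joining the blocks $y_a$ and $y_{a+1}$ enlarges $L(y_1,\dots,y_k)$. This gives a surjection $\widetilde m_a$ which lifts $m_a$ and is the identity on $\cN$. These maps are induced by the identity of $E_y$, so different joinings commute. Hence $\sum_a(-1)^a\widetilde m_a$ makes the direct sums $\widetilde Z_k$, $k\geq2$, into a complex, where we put $\widetilde Z_1=0$.

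Since $Z_1=0$, Lemma \ref{ses} gives an exact sequence of complexes
\begin{equation}\label{complexes}
0\to\cN_\bullet\to\widetilde Z_\bullet\to Z_\bullet\to0 .
\end{equation}
Here $\cN_1=0$, and for $k\ge2$ the term $\cN_k$ has one copy of $\cN$ for each composition with $k$ parts.

\begin{lem}\label{H2}
$H_2(\widetilde Z_\bullet)=0$.
\end{lem}

\begin{proof}
Let $Q=H_2(\widetilde Z_\bullet)$, the cokernel of $\widetilde Z_3\to\widetilde Z_2$. Each cut $y=y_1y_2$ into two nonempty words gives a map $E_y\to Q$, and the images of these maps span $Q$. Two different cuts of $y$ divide it into three blocks, and the difference of the two maps factors through the image of $\widetilde Z_3$. So we obtain one map $\phi_y:E_y\to Q$, independent of the cut.

Any layer with target $y$ involves at most two adjacent letters of $y$. Some cut leaves these letters in the same block. Computing with that cut, we see that $\phi$ is invariant under crossing layers, and that $\phi_y(\upsilon g)=0$ for every $u$-layer $\upsilon$. By \eqref{span}, every $\phi_y$ is zero.
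\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(2)]
We must show that $\cN=0$. By Lemma \ref{short} we may assume $\ell(\lam)\ge4$. Then $H_3(Z_\bullet)=0$ by Theorem \ref{bar}. The sequence \eqref{complexes} gives an exact sequence
$$H_3(Z_\bullet)\to H_2(\cN_\bullet)\to H_2(\widetilde Z_\bullet).$$
By Lemma \ref{H2} we get $H_2(\cN_\bullet)=0$, so the differential $\cN_3\to\cN_2$ is surjective.

On the other hand, the sum of the coordinates is a surjection $\cN_2\to\cN$. It kills the image of the differential $\widetilde m_2-\widetilde m_1$. Hence $\cN=0$. This proves $(A_\lam)$ for every $\lam$, and Lemma \ref{reduce} finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor1} and \ref{cor2}]
Over a field, the indecomposable tilting module of highest weight $\lam$ is a summand of $T_y$ whenever $|y|=\lam$. For $q^{1/N}=1$ our modules are the finite dimensional rational modules of the split simply connected group. This gives Corollary \ref{cor1}.

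For Corollary \ref{cor2}, lift the vertices uniquely along $\Phi$. This defines a braided functor $\cD\to\cV$. Every relation in (R1)--(R4) is an equality of morphisms between small words, so it holds in $\cV$. By Theorems \ref{main1} and \ref{main2} we obtain a functor $\Psi:\Fund_K\to\cV$ with $\Phi\Psi=1$. Its image contains all morphisms between small words, and these generate $\cV$. So $\Psi$ is full, and it is inverse to $\Phi$.
\end{proof}

\end{document}
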